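\documentclass[runningheads,envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\spnewtheorem{alg}[theorem]{Algorithm}{\bfseries}{\rmfamily}
\newcommand{\Inf}{\mathsf{Inf}}
\newcommand{\CPre}{\mathsf{CPre}}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\Z}{\mathcal{Z}_\varphi}
\newcommand{\Sys}{\mathcal{S}_\varphi}
\newcommand{\Build}{\textup{\textsc{Build}}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\softO}{\widetilde{\mathcal{O}}}
\newcommand{\proofof}[1]{\medskip\noindent\textbf{Proof of #1:}}

\begin{document}

\title{Solving Emerson-Lei Games\\ in Nearly Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Emerson-Lei Games in Nearly Quadratic Time}
\institute{}
\maketitle

\begin{abstract}
Emerson-Lei conditions subsume the winning conditions commonly used in
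reactive synthesis. The cost of solving the corresponding games is by now
well understood as a function of the condition, but not as a function of the
arena. For $n$ nodes and $m$ edges, the bounds for general algorithms contain
a factor $mn$, which is cubic on dense arenas. Quadratic time is known for
B\"uchi and generalized B\"uchi conditions. Already for parity games with
three priorities and for GR[1], the best known dependence on $n$ is $n^{5/2}$.

We show that games with any fixed Emerson-Lei condition, and hence with any
fixed $\omega$-regular condition, can be solved deterministically in time
$n^2(\log n)^{\bigO(1)}$. On dense arenas this is optimal up to the
logarithmic factors. Parity games with three priorities take time
$\bigO(n^2\log n)$, and GR[1] games with $k_1$ assumptions and $k_2$
guarantees take time $\bigO(k_1k_2n^2\log n)$. Games with $k$ colors, or with
$k$ Rabin or Streett pairs, take time $\bigO((k!\cdot n^2)^{1+\varepsilon})$
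for every $\varepsilon>0$. We give applications to synthesis, to
$\mu$-calculus model checking and to stochastic games.
\end{abstract}

\section{Introduction}

Two-player games on finite graphs are the algorithmic core of reactive
synthesis~\cite{PnueliR89}. In these games the arena is typically very large,
while the winning condition is small.

Emerson-Lei (EL) conditions~\cite{EmersonL87} are arbitrary Boolean
combinations of requirements that some color occurs infinitely often. They
include B\"uchi, GR[1], parity, Rabin, Streett and Muller conditions, and
deciding the winner is \textsc{PSpace}-complete~\cite{HunterD05}. Hausmann,
Lehaut and Piterman~\cite{HLP24} turn the Zielonka tree of the condition into
a system of fixpoint equations. This solves games with $n$ nodes, $m$ edges
and $k$ colors in time $\bigO(k!\cdot m\cdot n^k)$. The quasipolynomial
techniques for parity games~\cite{CaludeJKLS17,JurdzinskiL17} remove $k$ from
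the exponent of $n$. In the form of universal trees, they have been adapted
to Rabin games by Majumdar, Sa\u{g}lam and Thejaswini~\cite{MST24}, and to
Streett and Emerson-Lei games by Hausmann, Jurdzi\'nski and
Piterman~\cite{HJP26}. Under the exponential time hypothesis, no algorithm
runs in time $2^{o(k\log k)}\cdot n^{\bigO(1)}$~\cite{CasaresPPST24}.

The dependence on the arena is less well understood. For a fixed condition,
the techniques above give time $\softO(mn)$, where $\softO$ hides
polylogarithmic factors. This is cubic on dense arenas. The recent
polynomial-time algorithms for parity games have much larger exponents
(see~\cite{Explicit26}). Chatterjee and Henzinger~\cite{ChatterjeeH14} broke
the $mn$ barrier for B\"uchi games, which they solve in time $\bigO(n^2)$.
Their method extends to generalized B\"uchi games~\cite{CDHL16}, but it
deteriorates as fixpoints are nested more deeply. It yields $n^{5/2}$ for
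parity games with three priorities~\cite{CHL17} and for GR[1]
games~\cite{CDHL16}. We are not aware of a subcubic bound for four priorities.

Here, we show that nearly quadratic time suffices for \emph{every} condition.
Our algorithm is deterministic and runs in time
\[
\bigO\Big(n^2\cdot|\Z|\cdot\binom{\lfloor\log_2 n\rfloor+2+h}{h}\Big),
\]
where $\Z$ is the Zielonka tree of the condition and $h$ is the largest number
of losing vertices on one of its branches. For a fixed condition, this is
nearly linear in the size of the adjacency matrix. The table lists the main
instances.

\begin{center}\footnotesize
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l@{\quad}l@{\quad}l}
condition & previous bound & new bound\\\hline
parity, $3$ priorities & $\bigO(\min\{mn,n^{5/2}\})$ \cite{CHL17}
  & $\bigO(n^2\log n)$\\
GR[1] & $\bigO(k_1k_2\min\{mn,n^{5/2}\})$ \cite{CDHL16}
  & $\bigO(k_1k_2n^2\log n)$\\
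parity, fixed $d\geq4$ & $\softO(mn)$ \cite{JurdzinskiL17}
  & $\bigO(n^2\log^{\lfloor d/2\rfloor}n)$\\
Rabin, Streett, $k$ pairs & $\softO(mn(k!)^{1+o(1)})$ \cite{MST24}
  & $\bigO((k!\cdot n^2)^{1+\varepsilon})$\\
any fixed EL condition & $\softO(mn)$, via \cite{JurdzinskiL17}
  & $\bigO(n^2\log^h n)$
\end{tabular}
\end{center}

We proceed in two steps. First, we unfold all least fixpoints in the
description of the winning region. For a fixed condition, this leaves a
system of constraints on $\softO(n)$ set variables. Maintaining the
controllable predecessors of one variable costs $m$, which explains the factor
$mn$. Second, we avoid most of this cost. We arrange the unfolding so that
each variable is enclosed between two others whose predecessor sets, in the
intended solution, differ in at most $p$ nodes. The budget $p$ is known in
advance, and only $\softO(n/p)$ variables have budget $p$. A node with more
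than $p$ relevant edges can then be discarded at once. The relevant edges of
the other nodes are kept in short lists that are handed down from coarser to
finer enclosures. A variable with budget $p$ thus costs $\bigO(np)$.

Several ideas come from earlier work. The decomposition of winning regions is
due to McNaughton~\cite{McNaughton93} and Zielonka~\cite{Zielonka98}.
Unfolding only one kind of fixpoint goes back to Seidl~\cite{Seidl96} and was
combined with universal trees in~\cite{ArnoldNP21}. Our halving scheme is that
of~\cite{JurdzinskiL17,LPSW22}, which is used beyond parity conditions
in~\cite{MST24,HJP26}. The observation that a small attractor-closed set
involves only nodes of small degree underlies~\cite{ChatterjeeH14}, and
neighbors are counted in a related way in incremental topological
ordering~\cite{BFGT16}. What is new is that we balance the unfolding by
predecessor sets, which makes the degree argument available at every depth of
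nesting, and that we maintain all the resulting lists together.

Section~\ref{sec:games} fixes notation and states the decomposition of winning
regions. Section~\ref{sec:solving} presents the constraint system and the
algorithm that solves it. Section~\ref{sec:appl} contains the applications.
All proofs that are not given in the text are in the appendix.

\section{Emerson-Lei Games and Zielonka Trees}\label{sec:games}

We recall the basic notions and put the classical analysis of winning regions
into the form that we need. Running times refer to the usual RAM model.

\paragraph{Emerson-Lei games.}
An \emph{arena} is a finite directed graph in which every node has a successor
and belongs to the \emph{existential} or to the \emph{universal} player. We
write $E(v)$ for the set of successors of $v$. A play is an infinite path,
formed by letting the owner of the current node pick the next one. Strategies
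may depend on the entire history. Every node $v$ carries a set $\gamma(v)$ of
colors from a finite set $C$. An \emph{Emerson-Lei formula} $\varphi$ is a
Boolean combination of atoms $\Inf\,c$ with $c\in C$, and a set $D\subseteq C$
satisfies $\Inf\,c$ if $c\in D$. The existential player wins a play if the set
of colors that occur infinitely often in it satisfies $\varphi$. Finite
prefixes are thus irrelevant for winning. These games are
determined~\cite{Zielonka98}. To \emph{solve} a game is to compute the set $W$
of nodes from which the existential player has a winning strategy.

\paragraph{Bipartite arenas.}
We work with arenas of the shape that arises in synthesis. A \emph{bipartite
arena} has a set $V$ of $n$ universal nodes, called \emph{states}, and a set
$K$ of $n'$ existential nodes, called \emph{choices}. Edges lead from states
to choices and from choices to states, and only states have colors. Here $W$
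denotes the set of winning states. A \emph{round} is a move to a choice
followed by a move to a state. For $X\subseteq V$ we put
\[
\Hit(X)=\{z\in K\mid E(z)\cap X\neq\emptyset\},\quad
\CPre(X)=\{v\in V\mid E(v)\subseteq\Hit(X)\}.
\]
Thus $\CPre(X)$ consists of the states from which the existential player can
force the next round to end in $X$. Since all nodes have successors, we have
$\Hit(V)=K$, $\CPre(V)=V$ and $\CPre(\emptyset)=\emptyset$. Throughout,
\[
q=\lceil n'/n\rceil\qquad\text{and}\qquad
\lambda=\lfloor\log_2 n\rfloor+2,\quad\text{so that }2n<2^\lambda\leq4n.
\]

An arbitrary arena with $n$ nodes becomes bipartite with $n$ states and at
most $2n$ choices, as follows. All old nodes become states. An old existential
node moves to a private choice, which has the old successors of that node. For
every old node $u$ there is a choice $z_u$ whose only successor is $u$, and an
old universal node has an edge to $z_u$ for each of its old successors $u$.
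This does not change the winning region.

\paragraph{Zielonka trees.}
The \emph{Zielonka tree} $\Z$ has vertices $s$ with labels $l(s)\subseteq C$.
A vertex $s$ is \emph{winning} if $l(s)\models\varphi$, and \emph{losing}
otherwise. The root has label $C$. The children of $s$ are labeled with the
maximal subsets of $l(s)$ on which $\varphi$ has the opposite truth value.
Consequently:
\begin{quote}
(Z)\quad If $D\subseteq l(s)$ is not contained in the label of any child of
$s$, then $D\models\varphi$ if and only if $s$ is winning.
\end{quote}
The tree has at most $e\cdot|C|!$ vertices~\cite{HLP24}. We put
$V_s=\{v\in V\mid\gamma(v)\subseteq l(s)\}$ and let $h(s)$ be the number of
losing vertices on the path from the root to $s$, both included. The
contribution of the condition to our running time is
\[
\Lambda=\sum_{s\in\Z}\binom{\lambda+h(s)}{h(s)}.
\]

\begin{example}\label{ex:trees}
In the following trees, each child lacks exactly one color of its parent.
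\begin{enumerate}
\item \emph{Parity condition:} With $d$ priorities, the tree is a path with
$d$ vertices. Here we give the empty set, which does not occur in plays, the
truth value of the least significant priority.
\item \emph{GR[1] condition:} For
$\varphi=\bigwedge_{i\leq k_1}\Inf\,a_i\to\bigwedge_{j\leq k_2}\Inf\,g_j$ with
$k_1,k_2\geq1$, the root is winning and has the losing children
$C\setminus\{g_j\}$. These have the winning leaves $C\setminus\{g_j,a_i\}$ as
children. Hence $\Lambda=\bigO(k_1k_2\log n)$.
\item \emph{Streett condition:} For
$\varphi=\bigwedge_{i\leq k}(\Inf\,r_i\to\Inf\,g_i)$, a branch removes some
$g_i$, then $r_i$, and continues with the remaining pairs. There are at most
$2e\cdot k!$ vertices, and $h(s)\leq k$.
\end{enumerate}
\end{example}

\paragraph{Secure pairs.}
We describe winning regions by a relative notion of winning.

\begin{definition}
Let $A\subseteq B\subseteq V$. The pair $(A,B)$ is \emph{secure} if the
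existential player has a strategy under which every play from $B\setminus A$
either reaches $A$ without previously visiting a state outside $B$, or visits
only states of $B\setminus A$ and satisfies $\varphi$.
\end{definition}

A winning strategy never leaves $W$. So $W$ is the largest set $B$ for which
$(\emptyset,B)$ is secure. The next two lemmas restate the analysis
of~\cite{McNaughton93,Zielonka98} without attractors. The first composes
secure pairs and the second decomposes them.

\begin{lemma}\label{lem:compose}
Let $A\subseteq B$. Each of the following implies that $(A,B)$ is secure.
\begin{enumerate}
\item[(a)] $B\setminus A\subseteq\CPre(A)$.
\item[(b)] There is a set $X$ such that $(A,X)$ and $(X,B)$ are secure.
\item[(c)] There is a winning vertex $s$ with
$B\setminus A\subseteq V_s\cap\CPre(B)$, and for every child $t$ of $s$ there
is a secure pair $(X_t,B)$ with
$A\subseteq X_t\subseteq A\cup(V\setminus V_t)$.
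\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:decompose}
Let $(A,B)$ be secure.
\begin{enumerate}
\item[(a)] We have $B\setminus A\subseteq\CPre(B)$, and $(X,B)$ is secure
whenever $A\subseteq X\subseteq B$.
\item[(b)] If $B\setminus A\subseteq V_s$ for a losing vertex $s$, then there
is a chain $A=M_0\subsetneq\dots\subsetneq M_r=B$ with the following property.
For all $i<r$, the pair $(M_i,M_{i+1})$ is secure, and
$M_{i+1}\setminus M_i$ is contained in $\CPre(M_i)$ or in $V_t$ for some child
$t$ of $s$.
\end{enumerate}
\end{lemma}

\section{Solving Emerson-Lei Games}\label{sec:solving}

Fix a bipartite arena. We first characterize its winning region by a system
of constraints in which the variables are nested in boxes of known size. We
then show how to solve such systems without traversing all edges for each
variable.

\paragraph{Box systems.}
A \emph{box} is a pair of variables. We start with two variables $\bot,\top$
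and the \emph{root box} $(\bot,\top)$. A box $(A,B)$ can be \emph{split} by a
fresh variable $X$, which creates the \emph{child boxes} $(A,X)$ and $(X,B)$.
The same box may be split several times, by different variables.

\begin{definition}
A \emph{box system} consists of the variables and boxes obtained by finitely
many splits, a \emph{level} $\lev(b)\in\{0,\dots,\lambda\}$ for each box $b$,
and a finite set of \emph{constraints}
\[
X\subseteq A\cup(U\cap\CPre(Y)),
\]
where $X,A,Y$ are variables and $U\subseteq V$ is a constant. The root box has
level $\lambda$. The \emph{budget} of a box $b$ is $p(b)=q\cdot2^{\lev(b)}$.

A \emph{solution} assigns a subset of $V$ to each variable, so that
$\bot=\emptyset$, $\top=V$, all constraints hold, and $A\subseteq B$ for every
box $(A,B)$. It is \emph{balanced} if
\[
|\Hit(B)\setminus\Hit(A)|\leq p(b)\qquad\text{for every box }b=(A,B).
\]
The \emph{cost} of the system is the number of constraints plus
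$\sum 2^{\lev(b)}$, where the sum has one term for each split and $b$ is the
box being split.
\end{definition}

When a solution is understood, we use the same letter for a variable and its
value. Since $\CPre(V)=V$, the inclusions $X\subseteq A\cup U$ and
$X\subseteq A$ are constraints.

\paragraph{The box system of an objective.}
We turn Lemmas~\ref{lem:compose} and~\ref{lem:decompose} into a box system.
The chain in Lemma~\ref{lem:decompose}(b) is not known in advance. We reserve
room for one step of it, of any kind, and treat the parts before and after
this step recursively with half the budget.

\begin{definition}\label{defn:system}
The system $\Sys$ is obtained by splitting the root box by a variable $R$,
giving level $\lambda$ to both child boxes, and calling $\Build$ on the box
$(\bot,R)$ and the root of $\Z$. For a box $b=(A,B)$ of level $j$ and a vertex
$s$ with children $t_1,\dots,t_d$ (possibly $d=0$), the call $\Build(b,s)$
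performs the first of the following cases that applies.
\begin{enumerate}
\item If $j=0$, add the constraint $B\subseteq A$.
\item If $s$ is winning, add the constraint
$B\subseteq A\cup(V_s\cap\CPre(B))$. Then, for $i=1,\dots,d$, split $b$ by a
variable $X_i$ into two boxes of level $j$, add the constraint
$X_i\subseteq A\cup(V\setminus V_{t_i})$, and call $\Build((X_i,B),t_i)$.
\item If $s$ is losing, split $b$ by a variable $Y$, split $(Y,B)$ by $X_0$,
and split $(X_{i-1},B)$ by $X_i$ for $i=1,\dots,d$. This cuts $b$ into
\[
(A,Y),\ (Y,X_0),\ (X_0,X_1),\ \dots,\ (X_{d-1},X_d),\ (X_d,B).
\]
The boxes $(A,Y)$ and $(X_d,B)$ get level $j-1$, and all other new boxes get
level $j$. Add the constraint $X_0\subseteq Y\cup\CPre(Y)$. Call
$\Build((A,Y),s)$, $\Build((X_d,B),s)$, and $\Build((X_{i-1},X_i),t_i)$ for
$i=1,\dots,d$.
\end{enumerate}
\end{definition}

\begin{example}
For a B\"uchi condition, $\Sys$ requires that $R\subseteq\CPre(R)$ and that
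$R$ is obtained from a set of accepting states in $2^\lambda-1$ steps of the
form $X_0\subseteq Y\cup\CPre(Y)$. The levels of these steps are
$1,2,1,3,1,2,1,\dots$. A balanced solution places each large layer of the
attractor at a step of high level, and leaves steps idle while waiting for it.
\end{example}

\begin{theorem}\label{thm:system}
In every solution of $\Sys$, the pair $(\emptyset,R)$ is secure. Conversely,
if $(\emptyset,B)$ is secure, then $\Sys$ has a balanced solution with $R=B$.
\end{theorem}

For the second claim, we halve chains with respect to the weight
$|X|+|\Hit(X)|/q$. The first summand ensures that boxes of level $0$ are
trivial, and the second ensures balance.

\begin{lemma}\label{lem:cost}
The system $\Sys$ has cost $\bigO(n\Lambda)$.
\end{lemma}

\paragraph{Solving box systems.}
Let $\hat V=\{\hat v\mid v\in V\}$ be a copy of $V$. We call the elements of
$I=V\uplus\hat V\uplus K$ \emph{items}, and those of $V\uplus\hat V$
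\emph{tails}. A set $X\subseteq V$ is represented together with its
predecessors by the set of items
\[
X^*=X\cup\{\hat v\mid v\in\CPre(X)\}\cup\Hit(X).
\]
The map $X\mapsto X^*$ is monotone, with $\emptyset^*=\emptyset$ and $V^*=I$.
To each tail we associate a set of choices:
\[
\out(u)=\{z\in K\mid u\in E(z)\},\qquad\out(\hat v)=E(v)\qquad(u,v\in V).
\]
A set $S$ of items is \emph{closed} if $\out(w)\subseteq S$ for every tail
$w\in S$. Every set $X^*$ is closed. Note that $\out$ follows universal edges
forwards and existential edges backwards; this lets us treat both players'
edges alike. In a balanced solution, a tail $w\in B^*$ of a box $b=(A,B)$ has
at most $p(b)$ elements of $\out(w)$ outside $A^*$. So it is never necessary
to store more than $p(b)+1$ of them.

\begin{alg}\label{alg:solve}
The algorithm keeps a set $S_X\subseteq I$ for each variable $X$, and a list
$L_b(w)$ for each box $b$ and tail $w$. Initially, $S_\bot=\emptyset$ and
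$S_X=I$ for $X\neq\bot$. The lists of the root box are $\out(w)$, and all
other lists are empty. The following rules are applied as long as possible.
Rule~6 may be used only when none of Rules~1--5 applies.
\begin{enumerate}
\item \emph{Order.} If $(A,B)$ is a box and $w\in S_A\setminus S_B$, delete
$w$ from $S_A$.
\item \emph{Constraint.} If $X\subseteq A\cup(U\cap\CPre(Y))$ is a constraint,
$v$ is a state in $S_X\setminus S_A$, and $v\notin U$ or $\hat v\notin S_Y$,
delete $v$ from $S_X$.
\item \emph{Copy.} If $b'=(A',B')$ is a child box of $b$,
$z\in L_b(w)\setminus L_{b'}(w)$, $z\notin S_{A'}$ and
$|L_{b'}(w)|\leq p(b')$, append $z$ to $L_{b'}(w)$.
\item \emph{Overflow.} If $b=(A,B)$ is a box, $w\in S_B$ and $|L_b(w)|>p(b)$,
delete $w$ from $S_B$.
\item \emph{Closure.} If $X$ splits $b$, $w\in S_X$ and
$z\in L_b(w)\setminus S_X$, delete $w$ from $S_X$.
\item \emph{Support.} If $X$ splits $b=(A,B)$, $z$ is a choice in
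$S_X\setminus S_A$, and there is no state $u\in S_X$ with $z\in L_b(u)$,
delete $z$ from $S_X$.
\end{enumerate}
The output assigns $S_X\cap V$ to each variable $X$.
\end{alg}

Sets only shrink and lists only grow, so the algorithm terminates. The next
lemma shows that the truncated lists contain all the information that is
needed.

\begin{lemma}\label{lem:lists}
For every box $b=(A,B)$ and tail $w$, we have
$L_b(w)\subseteq\out(w)\setminus S_A$ at all times. Whenever none of
Rules~1--5 applies, equality holds for all tails $w\in S_B$, and all sets
$S_X$ are closed.
\end{lemma}

\begin{lemma}\label{lem:correct}
If a box system has a balanced solution, then the output of
Algorithm~\ref{alg:solve} is a solution that contains every balanced solution,
variable by variable.
\end{lemma}

\begin{lemma}\label{lem:time}
On a box system of cost $\kappa$ over an arena with $m$ edges,
Algorithm~\ref{alg:solve} can be implemented to run in time
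$\bigO(m+nq\kappa)$.
\end{lemma}

Putting the two parts together, we obtain our main result.

\begin{theorem}\label{thm:main}
Given $\Z$ and the sets $V_s$, an Emerson-Lei game on a bipartite arena with
$n$ states and $n'$ choices can be solved deterministically in time
$\bigO(n(n+n')\Lambda)$. On an arbitrary arena with $n$ nodes, it can be
solved in time $\bigO(n^2\Lambda)$.
\end{theorem}
\begin{proof}
Construct $\Sys$ and run Algorithm~\ref{alg:solve} on it. By
Theorem~\ref{thm:system}, there is a balanced solution with $R=W$. By
Lemma~\ref{lem:correct}, the output is therefore a solution with
$R\supseteq W$. By Theorem~\ref{thm:system} again, $(\emptyset,R)$ is secure,
so $R=W$. Lemmas~\ref{lem:cost} and~\ref{lem:time} give the running time
$\bigO(m+n^2q\Lambda)$, where $m\leq2nn'$ and $nq\leq n+n'$. For arbitrary
arenas, we use the transformation from Section~\ref{sec:games}, for which
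$n'\leq2n$.\qed
\end{proof}

\begin{corollary}\label{cor:instances}
Let $\varepsilon>0$ be fixed. Games with $n$ nodes can be solved in time
\begin{enumerate}
\item $\bigO(n^2\log^hn)$ for a fixed Emerson-Lei formula, where
$h=\max_sh(s)$;
\item $\bigO(n^2\log^{\lfloor d/2\rfloor}n)$ for parity conditions with a
fixed number $d$ of priorities;
\item $\bigO(k_1k_2n^2\log n)$ for GR[1] conditions with $k_1$ assumptions and
$k_2$ guarantees;
\item $\bigO((k!\cdot n^2)^{1+\varepsilon})$ for Rabin and Streett conditions
with $k$ pairs;
\item $\bigO((k!\cdot n^2)^{1+\varepsilon})$ for Emerson-Lei conditions with
$k$ colors, after evaluating $\varphi$ on the $2^k$ sets of colors.
\end{enumerate}
\end{corollary}
\begin{proof}
Items 1--3 follow from Theorem~\ref{thm:main} and Example~\ref{ex:trees}. In
item~2 we exchange the players if necessary, so that at most
$\lfloor d/2\rfloor$ vertices are losing. The same exchange reduces Rabin
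games to Streett games. For items 4 and~5, put $\delta=2^\varepsilon-1$. Since
$h(s)\leq k+1$, the binomial theorem gives
\[
\binom{\lambda+h(s)}{h(s)}\leq(1+\delta)^\lambda(1+1/\delta)^{h(s)}
\leq n^\varepsilon\cdot2^{\bigO(k)}.
\]
The tree has $\bigO(k!)$ vertices. The children of all possible labels can be
tabulated in time $2^{\bigO(k)}$, and each set $V_s$ takes time $\bigO(kn)$.
Finally, $2^{\bigO(k)}=\bigO((k!)^\varepsilon)$.\qed
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:compose} is constructive, so the computed solution
describes a winning strategy. At a losing vertex, the current state determines
the box whose strategy is followed. At a winning vertex, the strategy cycles
through the children. A branch of $\Z$ therefore suffices as memory.
\end{remark}

For every fixed non-constant $\varphi$, the bound is optimal in terms of $n$
up to logarithmic factors. To see this, take $n/4$ winning sinks, $n/4$ losing
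sinks, and $n/2$ existential nodes with edges to all losing sinks. Adding or
redirecting any one edge from an existential node to a winning sink changes
the winning region, so $\Omega(n^2)$ entries of the input must be read. The
product of $n^2$ and the size of the Zielonka tree is also hard to avoid. For
generalized B\"uchi conditions with $k$ colors, the tree has $k+1$ vertices,
and a combinatorial algorithm with running time
$\bigO((kn^2)^{1-\varepsilon})$ would refute the combinatorial Boolean matrix
multiplication conjecture~\cite{CDHL16}.

\section{Synthesis and Model Checking}\label{sec:appl}

In this section we apply Theorem~\ref{thm:main} to the games that arise in
synthesis and verification.

\subsection{Game Structures}

A \emph{game structure}~\cite{BloemJPPS12,HLP24} has sets $\mathcal X$ and
$\mathcal Y$ of Boolean input and output variables. Its states are the
$N=2^{|\mathcal X|+|\mathcal Y|}$ valuations. In each round, the environment
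picks the next input. The system then picks the next output, subject to a
transition relation on states, and loses if it cannot do so. The transition
relation can contain $N^2$ pairs, so a factor $mn$ amounts to at least $N^3$
in the worst case. We save the factor $2^{|\mathcal Y|}$.

\begin{corollary}
Given the transition table of a game structure, an Emerson-Lei condition on
its states, the tree $\Z$ and the sets $V_s$, the winning region of the system
can be computed in time $\bigO(2^{|\mathcal X|}N^2\Lambda)$, where $\Lambda$
is taken for $n=N$.
\end{corollary}
\begin{proof}
The choices are the $2^{|\mathcal X|}N$ pairs of a state and an input. As long
as some choice has no successor, delete it together with its state, which is
losing. This takes linear time and leaves a bipartite arena, to which we apply
Theorem~\ref{thm:main}.\qed
\end{proof}

\subsection{Regular Objectives and the $\mu$-Calculus}

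\begin{corollary}
The following problems can be solved in time $n^2(\log n)^{\bigO(1)}$ on
graphs with $n$ nodes:
\begin{enumerate}
\item solving games with a fixed $\omega$-regular objective, such as a fixed
LTL formula;
\item model checking a fixed formula of the modal $\mu$-calculus;
\item computing the almost-sure winning region in turn-based stochastic games
with a fixed $\omega$-regular objective.
\end{enumerate}
\end{corollary}
\begin{proof}
Each problem reduces in time $\bigO(n^2)$ to a parity game with $\bigO(n)$
nodes and a constant number of priorities. For item~1, take the product with a
deterministic parity automaton. For item~2, take the model checking
game~\cite{EmersonJS01}. For item~3, take the product and apply the reduction
of~\cite{ChatterjeeJH03}. It maps almost-sure winning in a stochastic parity
game with $n$ nodes and $d$ priorities to winning in a two-player parity game
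with $\bigO(dn)$ nodes and $\bigO(d)$ priorities.\qed
\end{proof}

\subsection{Refining the Specification}

Specifications are often developed by excluding further states or by allowing
further behavior of the environment. Our algorithm does not have to be
restarted after such changes.

\begin{corollary}\label{cor:updates}
Consider an online sequence of updates to a bipartite arena. Each update
either adds a new edge from a state to a choice, or forbids a new state, so
that plays visiting it are lost by the existential player. The winning region
can be maintained in total time $\bigO(n(n+n')\Lambda)$ for the whole
sequence.
\end{corollary}

\section{Conclusions and Future Work}

We have shown that, up to logarithmic factors, the quadratic bound known for
B\"uchi games holds for every fixed $\omega$-regular objective. This settles
the exponent of these games on dense arenas. The algorithm is uniform in the
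objective, and its running time can be read off from the Zielonka tree.

Several questions remain. We gain nothing on arenas with $m=\bigO(n)$ edges,
where time $\bigO(n^{2-\varepsilon})$ is open even for B\"uchi games. We have
not tried to reduce the space, for which our bound is the same as for the
time. Finally, the constraints of $\Sys$ only involve sets of states and
$\CPre$, but the speed-up relies on explicit lists of edges. It would be
interesting to know whether budgets can also help solvers based on binary
decision diagrams.

\appendix

\section{Proofs for Section~\ref{sec:games}}

\proofof{Lemma~\ref{lem:compose}}
In case (a), the existential player reaches $A$ in one round. In case (b), she
follows the strategy for $(X,B)$ until the play is in $X$. If it is not in $A$
at that point, she continues with the strategy for $(A,X)$.

Consider case (c). If $s$ is a leaf, she keeps the play in $B$ until it
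reaches $A$, which is possible since $B\setminus A\subseteq\CPre(B)$. A play
that avoids $A$ stays in $V_s$ and is winning by (Z).

If $s$ is not a leaf, she goes through its children in cyclic order. For the
current child $t$, she follows the strategy for $(X_t,B)$ until the play is in
$X_t$. If it is not in $A$ at that point, she plays one round that ends in $B$
and passes to the next child. The play does not leave $B$ before it reaches
$A$. Suppose that it never reaches $A$. If the current child changes finitely
often, then a suffix of the play follows the strategy for some $(X_t,B)$ and
avoids $X_t$, so the play is winning. Otherwise, for every child $t$, the play
visits $X_t\setminus A\subseteq V\setminus V_t$ infinitely often. The set of
colors that occur infinitely often is then contained in $l(s)$ but in no
$l(t)$, and the play is winning by (Z).\qed

\proofof{Lemma~\ref{lem:decompose}}
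Let $\sigma$ be a strategy showing that $(A,B)$ is secure. Under $\sigma$, the
first round from a state of $B\setminus A$ ends in $B$. Moreover, $\sigma$
also shows that $(X,B)$ is secure for $A\subseteq X\subseteq B$. This proves
(a).

For (b), we may assume that $A\neq B$. It suffices to find $M_1$, because
$(M_1,B)$ is then secure by (a) and we can continue by induction on
$|B\setminus A|$. If $B\setminus A$ contains a state $v\in\CPre(A)$, we take
$M_1=A\cup\{v\}$. So assume that there is no such state.

Call a finite play \emph{inner} if it follows $\sigma$, begins and ends in a
state, and has all its states in $B\setminus A$. Every inner play can be
extended by one round to an inner play. Indeed, its last state is not in
$\CPre(A)$, so the universal player can move to a choice with no successor in
$A$, and $\sigma$ answers with a state of $B$.

We claim that there are an inner play $\pi$ and a child $t$ of $s$ such that
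all inner extensions of $\pi$, including $\pi$ itself, end in $V_t$. Suppose
not. Starting from any inner play, we extend it by one round, and then, for
each child $t$ in turn, to an inner play that ends outside $V_t$. Repeating
this forever gives an infinite play that follows $\sigma$, stays in
$B\setminus A\subseteq V_s$, and visits each $V\setminus V_t$ infinitely
often. As $s$ is losing, this play violates $\varphi$ by (Z), contradicting
the choice of $\sigma$. (In particular, the present case does not arise when
$s$ is a leaf.)

Let $M_1$ consist of $A$ and the last states of all inner extensions of $\pi$.
Then $A\subsetneq M_1\subseteq B$ and $M_1\setminus A\subseteq V_t$. From a
state $v\in M_1\setminus A$, the existential player fixes an inner extension
of $\pi$ that ends in $v$ and plays as $\sigma$ does after it. The play stays
in $M_1\setminus A$ until it reaches $A$, and it satisfies $\varphi$ if it
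never does. Hence $(A,M_1)$ is secure.\qed

\section{Proofs for Section~\ref{sec:solving}}

\proofof{Theorem~\ref{thm:system}}
Fix a solution. We show by induction over the recursion that every box $(A,B)$
passed to $\Build$ is a secure pair. In case~1 we have $A=B$. In case~2, the
pairs $(X_i,B)$ are secure by induction, and the constraints supply the other
hypotheses of Lemma~\ref{lem:compose}(c). In case~3, the pair $(Y,X_0)$ is
secure by Lemma~\ref{lem:compose}(a), and the other pairs in the displayed
sequence are secure by induction. So $(A,B)$ is secure by
Lemma~\ref{lem:compose}(b). The initial call gives the first claim.

For the second claim, put
\[
\wt(X)=|X|+|\Hit(X)|/q\qquad(X\subseteq V).
\]
This function is monotone, and its values lie in $[0,2n]$. For $A\subseteq B$,
we call $\wt(B)-\wt(A)$ the \emph{gap} of $(A,B)$. We construct a solution in
which every box $b$ has gap less than $2^{\lev(b)}$. Such a solution is
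balanced.

We assign the given set to $R$. The first three boxes have gap at most
$2n<2^\lambda$. We assign the other variables from the top of the recursion
downwards, maintaining the following invariant for each call
$\Build((A,B),s)$ at level $j$:
\begin{center}
$(A,B)$ is secure,\quad $B\setminus A\subseteq V_s$,\quad and\quad
$\wt(B)-\wt(A)<2^j$.
\end{center}
It holds for the initial call, as $V_s=V$ for the root $s$. It also holds
whenever $A=B$. Every variable created by the call will get a value between
$A$ and $B$, so all new boxes of level $j$ have gap less than $2^j$.

In case~1 we have $|B\setminus A|\leq\wt(B)-\wt(A)<1$, so $B\subseteq A$.

In case~2 we put $X_i=A\cup(B\setminus V_{t_i})$. By
Lemma~\ref{lem:decompose}(a), the constraints hold and $(X_i,B)$ is secure.
Also $B\setminus X_i\subseteq V_{t_i}$, so the invariant holds for the
recursive calls.

In case~3, if $A=B$, we assign this set to all new variables. Otherwise, take
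the chain $M_0,\dots,M_r$ from Lemma~\ref{lem:decompose}(b). Let $i<r$ be the
largest index with $\wt(M_i)-\wt(A)<2^{j-1}$; the index $0$ has this property.
Either $i+1=r$, or $\wt(M_{i+1})-\wt(A)\geq2^{j-1}$. In both cases
\[
\wt(B)-\wt(M_{i+1})<2^{j-1}.
\]
We put $Y=M_i$. If $M_{i+1}\setminus M_i\subseteq\CPre(M_i)$, we put
$X_0=\dots=X_d=M_{i+1}$. Otherwise $M_{i+1}\setminus M_i\subseteq V_{t_g}$ for
some $g$, and we put $X_0=\dots=X_{g-1}=M_i$ and $X_g=\dots=X_d=M_{i+1}$.
Either way, the constraint on $X_0$ holds, and so does the invariant for the
calls with $t_1,\dots,t_d$. The two boxes of level $j-1$ have the values
$(A,M_i)$ and $(M_{i+1},B)$. They are secure by Lemma~\ref{lem:compose}(b),
their differences are contained in $V_s$, and their gaps are less than
$2^{j-1}$. So the invariant holds for the two remaining calls as well.\qed

\proofof{Lemma~\ref{lem:cost}}
Write $\beta(s)=\binom{\lambda+h(s)}{h(s)}$. A call with vertex $s$ is reached
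from the initial call by descending the path from the root to $s$. At each of
the $h(s)$ losing vertices on this path, the level is lowered some number of
times, each time by selecting one of two boxes. These numbers form a tuple of
$h(s)$ non-negative integers with sum at most $\lambda$, and there are
$\beta(s)$ such tuples. A tuple with sum $\lambda-j$ accounts for at most
$2^{\lambda-j}$ calls, all at level $j$. Hence the sum of $2^j$ over all calls
with vertex $s$, where $j$ is the level of the call, is at most
$2^\lambda\beta(s)$.

Let $d(s)$ be the number of children of $s$. A call at level $j$ performs at
most $d(s)+2$ splits, all of boxes of level $j$, and adds at most $d(s)+1$
constraints. Including the first split, the cost is therefore at most
\[
2^\lambda+2^\lambda\sum_s(2d(s)+3)\beta(s).
\]
Since $\beta(s)\leq\beta(t)$ for every child $t$ of $s$, we have
$\sum_sd(s)\beta(s)\leq\Lambda$. So the cost is at most $4n(1+5\Lambda)$.\qed

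\proofof{Lemma~\ref{lem:lists}}
The inclusion holds for the root box because $S_\bot=\emptyset$. For any other
box $(A,B)$, an entry lies outside $S_A$ when Rule~3 appends it, and $S_A$
only shrinks afterwards.

Now suppose that none of Rules~1--5 applies. By Rule~1, $S_A\subseteq S_B$ for
every box $(A,B)$. We argue by induction over the splits. Equality holds for
the root box by initialization. The set $S_\bot$ is empty and hence closed.
The set $S_\top$ is closed because no rule deletes a choice from it.

Let $X$ split a box $b=(A,B)$ for which equality is already established. To
see that $S_X$ is closed, take a tail $w\in S_X\subseteq S_B$ and
$z\in\out(w)$. If $z\in S_A$, then $z\in S_X$. Otherwise $z\in L_b(w)$, and
$z\in S_X$ because Rule~5 does not apply.

Next, let $b'=(A',B')$ be one of the two child boxes, and take a tail
$w\in S_{B'}\subseteq S_B$. As Rule~4 does not apply,
$|L_{b'}(w)|\leq p(b')$. As Rule~3 does not apply either,
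\[
L_{b'}(w)\supseteq L_b(w)\setminus S_{A'}
=(\out(w)\setminus S_A)\setminus S_{A'}=\out(w)\setminus S_{A'},
\]
where the last step uses $S_A\subseteq S_{A'}$.\qed

\proofof{Lemma~\ref{lem:correct}}
Fix a balanced solution. We show that $X^*\subseteq S_X$ holds for all
variables $X$ throughout the run. This is true initially. We check that no
rule deletes an element of $X^*$ from $S_X$.
\begin{itemize}
\item Rule~1: We have $A^*\subseteq B^*\subseteq S_B$ and $w\notin S_B$, so
$w\notin A^*$.
\item Rule~2: By the invariant, $v\notin A$ and $v\notin U\cap\CPre(Y)$. The
constraint gives $v\notin X$.
\item Rule~4: Suppose that $w\in B^*$. Since $B^*$ is closed,
$\out(w)\subseteq\Hit(B)$. Also $\Hit(A)\subseteq S_A$. By
Lemma~\ref{lem:lists}, $L_b(w)\subseteq\Hit(B)\setminus\Hit(A)$. Balance gives
$|L_b(w)|\leq p(b)$, so the rule does not apply.
\item Rule~5: If $w\in X^*$, then $z\in\out(w)\subseteq X^*\subseteq S_X$, so
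the rule does not apply.
\item Rule~6: Suppose that $z\in\Hit(X)$, and pick $u\in X\cap E(z)$. Since
none of Rules~1--5 applies, we have $u\in S_X\subseteq S_B$, and
Lemma~\ref{lem:lists} gives $z\in\out(u)\setminus S_A=L_b(u)$. So the rule
does not apply.
\end{itemize}
Thus the output contains every balanced solution. As one exists, the invariant
also gives $S_\top=I$.

It remains to show that the output is a solution. From now on, $X$ denotes
$S_X\cap V$ at termination. We have $\bot=\emptyset$ and $\top=V$, and Rule~1
gives $A\subseteq B$ for every box $(A,B)$. We claim that
\[
S_X\cap K\subseteq\Hit(X)\qquad\text{for every variable }X.
\]
This is clear for $\bot$ and $\top$. Let $X$ split $b=(A,B)$, where the claim
holds for $A$, and let $z\in S_X\cap K$. If $z\in S_A$, then
$z\in\Hit(A)\subseteq\Hit(X)$. Otherwise, as Rule~6 does not apply, there is a
state $u\in X$ with $z\in L_b(u)\subseteq\out(u)$, and again $z\in\Hit(X)$.

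Now let $\hat v\in S_Y$. By Lemma~\ref{lem:lists}, $S_Y$ is closed, so
$E(v)\subseteq S_Y\cap K\subseteq\Hit(Y)$, that is, $v\in\CPre(Y)$. Since
Rule~2 does not apply, all constraints hold.\qed

\proofof{Lemma~\ref{lem:time}}
There are $\bigO(nq)$ items, and $\bigO(1+\kappa)$ variables, boxes and
constraints. We store the sets $S_X$ as bit vectors; each bit changes at most
once. Every list $L_b(w)$ has at most $p(b)+1$ entries. For the root box this
holds because $n'\leq q2^\lambda$, and for the other boxes it is enforced by
Rule~3.

When a choice $z$ enters a list $L_b(w)$, where $b=(A,B)$, we create a
\emph{record} $(X,w,z)$ for each variable $X$ that splits $b$. The same is
done for the initial entries of the root box. A split of $b$ thus receives at
most $2n(p(b)+1)=\bigO(nq2^{\lev(b)})$ records, and there are
$\bigO(nq\kappa)$ records in total. The record $(X,w,z)$ is responsible for
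\begin{itemize}
\item copying $z$ to the lists of $w$ in the boxes $(A,X)$ and $(X,B)$ by
Rule~3, with a flag for each copy that has been made;
\item the instance of Rule~5 for $X$, $w$ and $z$;
\item if $w$ is a state, its contribution to a counter $\#(X,z)$ that holds
the number of states $u\in S_X$ with $z\in L_b(u)$.
\end{itemize}
We link the record to the three bits $z\in S_A$, $z\in S_X$ and $w\in S_X$,
and queue it when it is created and whenever one of these bits changes. The
length condition in Rule~3 can only turn from true to false, so it needs no
trigger. Each record is therefore processed at most four times.

Rules~1, 2 and~4 have $\bigO(nq)$ instances for each box or constraint. An
instance of Rule~1 or~2 depends on at most three bits, and we queue it
initially and whenever one of them changes. An instance of Rule~4 is queued
when its list reaches length $p(b)+1$.

The instances $(X,z)$ of Rule~6 are kept in a second queue, which is served
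only when the first is empty. At that point none of Rules~1--5 applies and all
counters are up to date. An instance is queued initially, when $z$ leaves
$S_A$, and whenever $\#(X,z)$ drops to zero. The last event is charged to the
record that causes it, and each record decrements its counter at most once.

When a record or instance is taken from a queue, its conditions are tested
and, if they hold, the rule is applied in constant time. Every applicable
instance is in a queue, so the algorithm stops when both queues are empty.
Setting up the root lists takes time $\bigO(m)$, and $nq\leq n+n'\leq m$. The
total time is $\bigO(m+nq\kappa)$.\qed

\section{Proof for Section~\ref{sec:appl}}

\proofof{Corollary~\ref{cor:updates}}
Let $F$ be the current set of forbidden states. The winning region is the
largest set $B$ disjoint from $F$ for which $(\emptyset,B)$ is secure. We add
the constraint $R\subseteq\bot\cup(V\setminus F)$ to $\Sys$. By
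Theorem~\ref{thm:system}, every solution then has $R$ contained in the winning
region, and some balanced solution has $R$ equal to it.

When a state is forbidden, we queue its instance of Rule~2 for the new
constraint. When an edge from $v$ to $z$ is added, we append $z$ to the root
list of $\hat v$. We then resume Algorithm~\ref{alg:solve}.

An update leaves $\Hit$ unchanged and can only shrink $\CPre$ and
$V\setminus F$. So a balanced solution after the update was already a balanced
solution before it, and its sets $X^*$ have not grown. The invariant
$X^*\subseteq S_X$ therefore survives the update, and the proofs of
Lemmas~\ref{lem:lists} and~\ref{lem:correct} apply to the resumed run. Sets
still only shrink and lists obey the same length bounds, so the accounting in
the proof of Lemma~\ref{lem:time} covers the whole sequence. There are at most
$n+nn'$ updates.\qed

\end{document}
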